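# Jannsen's vanishing conjecture for regular Galois representations

Claude

*Autonomous unpublished manuscript*

## Contents

Introduction
0 Notations and conventions
1 The Kummer construction
2 Proof of the main theorem
A Families with prescribed local behaviour
B Patching
C Potential automorphy

# Introduction

Let $F$ be a number field and $S$ a finite set of places containing those above $p$. Soulé [So] deduced from Borel's computation of $K_*(F)\otimes\mathbb Q$ that
$$H^2(G_{F,S},\mathbb Q_p(n))=0\qquad(n\ge2).$$
This gives the dimension of the groups containing the cyclotomic elements, which Huber and Kings [HK] recovered as degenerations of Eisenstein classes. For a smooth projective variety $X$ with good reduction outside $S$, Jannsen [J] conjectured that
$$H^2\big(G_{F,S},H^i(\overline X,\mathbb Q_p(n))\big)=0\qquad(n\ge i+2).$$
This is, for example, the hypothesis left open in Kings's theorem on the Tamagawa number conjecture for CM elliptic curves [Ki].

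For modular forms and for Hecke characters of imaginary quadratic fields, Euler systems give the vanishing outside an unspecified finite set of twists. In the CM case it is also known at regular primes. See [Ka], [Ba] and the first section of [Ki]. We prove it in an explicit range and in every dimension.

**Theorem.** *Let $F$ be totally real, or a CM field not contained in $F^+(\zeta_p)$. Let $V$ be a strongly irreducible $m$-dimensional $p$-adic representation of $G_{F,S}$, with $p\nmid 2(m+1)$. Assume that $V$ is Hodge–Tate regular and potentially diagonalizable at $p$, and satisfies the sign condition of 1.2.1. If all Hodge–Tate weights of $V$ are $\le-3$, then*
$$H^2(G_{F,S},V)\xrightarrow{\ \sim\ }\bigoplus_{v\in S}H^2(F_v,V).$$
*If $V$ is a subquotient of $H^i(\overline X)(n)$ with $n\ge i+3$, both sides vanish.*

We assume no automorphy, no self-duality, no ordinarity and nothing about the reduction of $V$. For a motive, potential diagonalizability holds at all large $p$. The theorem applies, for instance, in all degrees to the powers of an elliptic curve over a CM field. It does not reach the twist $n=i+2$, nor representations with repeated Hodge–Tate weights.

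Here is the idea. By duality we must exclude an extension $0\to W\to\mathcal E\to1\to0$, with $W=V^\vee(1)$, which splits at $p$. Such an extension runs against the weight filtration of a mixed motive. We glue $\mathcal E$ to its dual along a Kummer extension, that is, a fibre of the first logarithm sheaf. The result is a polarized representation $\rho$.

The wrong direction of $\mathcal E$ forces all subrepresentations of $\operatorname{ad}\rho$ to have non-positive Euler characteristic. We deduce that, over a larger field, $\rho$ is a degeneration of representations with full monodromy. After an induction these lie in a Hida family on a definite unitary group. Hence so does the representation induced from $\rho$. It is then classical, and its weights are impossible.

Deforming a non-split reducible representation and shrinking the reducible locus by base change is the method of Skinner and Wiles [SW]. Bellaïche and Chenevier [BC] use such degenerations in the opposite direction, to construct Selmer classes. The automorphy theorem we need follows the plan of [BLGGT], including Harris's tensor product trick [Ha] and Taylor's argument [Ta], but it has to work without residual irreducibility. For this we borrow from the relative deformation theory of [FKP] and use the auxiliary primes of [T1] and of [P], [NT]. The closest automorphy theorems, in rank two, are [T3] and [DT].

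**Overview:** Chapter 1 contains the construction of $\rho$ and the results. Chapter 2 proves them, granting theorem C.1.1. The three appendices prove C.1.1 and are independent of chapters 1 and 2.

# 0 Notations and conventions

The prime $p$ is odd. Coefficients lie in a finite extension $E/\mathbb Q_p$, enlarged when necessary, with integers $\mathcal O$ and uniformizer $\varpi$. The cyclotomic character $\varepsilon$ has Hodge–Tate weight $-1$. We put $G_K^0=G_{K(\mu_{p^\infty})}$ and write $c$ for complex conjugations.

A representation is *strongly irreducible* if it is absolutely irreducible on every open subgroup. It is *regular* if it is de Rham with distinct Hodge–Tate weights at each embedding. If $U$ is de Rham, $\det U$ is an algebraic Hecke character. Its weight divided by $\dim U$ is the *weight* of $U$.

A local representation is *potentially diagonalizable* if, over a finite extension, it lies on the same component of a crystalline lifting ring as a sum of characters. This is independent of lattices. It holds for crystalline representations of unramified fields with weights in an interval of length $p-2$ ([BLGGT] 1.4.1, 1.4.3).

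For a CM field $L$, a *polarized* representation is a homomorphism from $G_{L^+}$ to the group $\mathcal G_n$ of [CHT], with totally odd multiplier, such that $G_L$ is the preimage of the identity component. Complex conjugations have invariants of dimension $n(n-1)/2$ on its adjoint representation.

*Base change* means composition with a solvable totally real extension. We may prescribe finitely many completions, and we do not shrink the images of the representations at hand ([CHT] 4.1.2). It preserves automorphy.

**Lemma 0.0.1. a)** *Polarized representations with the same multiplier and semisimplified reduction can be conjugated into $\mathcal G_n(\mathcal O)$ so that their reductions are equal.*

**b)** *At a place prime to $p$, two representations whose monodromy operators have the same Jordan type lie, over a finite extension, on a common component of the lifting ring.*

*Proof.* a) Take a self-dual lattice. Rescale along invariant isotropic subspaces of the reduction until the reduction is semisimple. Two polarizations of it differ by a self-adjoint automorphism, and this has a square root which is a polynomial in it.

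b) As in [BLGGT] 1.4.1, lattices do not matter. So assume the monodromy operators equal. High powers of the two Frobenius matrices then differ by $\exp(p^2z)$, with $z$ integral and commuting with the monodromy. Join them by $\exp(pTz)$. □

# 1 The Kummer construction

## 1.1 Selmer groups

Let $K$ be totally real of degree $d$. Let $U$ be a de Rham representation of $G_{K,S}$, possibly twisted by a character of odd order. Let $\operatorname{Sel}(U)\subset H^1(K,U)$ consist of the classes which are unramified outside $S$ and de Rham at $p$. Let $\operatorname{Sel}^*(U)\subset H^1(K,U^\vee(1))$ be the dual Selmer group. Call their dimensions $h(U)$ and $h^*(U)$.

**Definition 1.1.1.** *The* Euler characteristic *of $U$ is*
$$\chi(U)=\sum_{\tau:K\to E}\#\{\text{negative $\tau$-Hodge–Tate weights of }U\}-\sum_{v\mid\infty}\dim U^{c_v}.$$

It is additive. If $U$ and $U^\vee(1)$ have no invariants, Poitou–Tate duality and the Bloch–Kato dimension formulae give
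$$0\le h(U)-h^*(U)-\chi(U)\le|S|\dim U.\tag{1}$$

## 1.2 Gluing an extension to its dual

**Definition 1.2.1.** *Let $F$ be totally real or CM. An $m$-dimensional representation $W$ of $G_{F,S}$ is* admissible *if it is strongly irreducible, regular, potentially diagonalizable at all $v\mid p$, and satisfies the following sign condition. If $m\ge2$ and $W|_{G_{KF}}$ extends to $G_K$ for a totally real $K\supset F^+$, then no complex conjugation acts on the extension by a scalar.*

Let $W$ be admissible of weight $w$, with Hodge–Tate weights $\ge2$. Suppose that $0\ne\xi\in H^1(G_{F,S},W)$ is trivial at all $v\mid p$.

By Soulé's theorem and duality, $W$ is not a finite order twist of a power of $\varepsilon$. Hence $w>4$. Restriction to a finite extension does not kill $\xi$. After composing $F$ with a totally real field we may therefore assume that $W$ is crystalline at $p$ and that we are in one of two cases.

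- **(R)** $F=K$ is totally real and $m\ge2$.
- **(C)** $F$ is CM, $K=F^+$, the places above $p$ split in $F/K$, and $W^c\not\cong W$ over every CM extension of $F$.

Indeed, if $W^c\cong W$, then $H^1(F,W)$ is the sum of the cohomology groups of the two extensions of $W$ to $G_K$. In case (C) the condition $F\not\subset K(\zeta_p)$ can be preserved.

Let $\mathcal E$ be the extension defined by $\xi$. Put $U'=(U^c)^\vee(-1)$ and $N=2m+2$.

**Proposition 1.2.2.** *After enlarging $S$ there is a homomorphism $\rho$ from $G_{K,S}$ to $\mathrm{GSp}_N(E)$ in case (R), and to $\mathcal G_N(E)$ in case (C), with multiplier $\varepsilon^{-1}$ and the following properties. The representation $\rho|_{G_F}$ has a unique composition series, with successive factors*
$$W,\quad1,\quad\varepsilon^{-1},\quad W',$$
*and it is the direct sum of these at every $v\mid p$.*

*Proof.* The sum $\mathcal E\oplus\mathcal E'$ defines a homomorphism to the Levi subgroup of the Siegel parabolic. Its lifts to the parabolic are given by $H^1(K,\mathfrak s)$, where $\mathfrak s\subset\operatorname{Hom}(\mathcal E',\mathcal E)$ is the abelian radical. There is an exact sequence
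$$0\to\mathfrak s_0\to\mathfrak s\to E(1)\to0,$$
and the constituents of $\mathfrak s_0$ have weights $w-2$ and $2w-2$.

The centre of the connected monodromy group of $\mathfrak s_0(-1)^{\rm ss}$ has no fixed vector. So there are infinitely many places $v$ at which Frobenius has no eigenvalue $1$ on $\mathfrak s_0(-1)$. Adding such places to $S$ does not change $H^1(G_{K,S},\mathfrak s_0)$. But $H^2(K_v,\mathfrak s)\neq0$ for every $v$, so $\dim H^1(G_{K,S},\mathfrak s)$ tends to infinity.

Hence some class is trivial at $p$ and has non-zero image in $H^1(K,E(1))$. It defines $\rho$. All three extensions between neighbouring factors are non-split. □

## 1.3 The main theorem

**Theorem 1.3.1 (The main theorem).** *Let $F$ be totally real, or CM with $F\not\subset F^+(\zeta_p)$. Let $V$ be admissible of dimension $m$, with $p\nmid2(m+1)$ and all Hodge–Tate weights $\le-3$.*

**a)** *The map $H^1(G_{F,S},V^\vee(1))\to\bigoplus_{v\mid p}H^1(F_v,V^\vee(1))$ is injective.*

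**b)** *The map $H^2(G_{F,S},V)\to\bigoplus_{v\in S}H^2(F_v,V)$ is bijective.*

Part b) follows from a) by Poitou–Tate duality. Part a) is proved in 2.4.

**Corollary 1.3.2 (Jannsen's conjecture).** *Let $F$ be as above and $X/F$ smooth and projective. Let $M$ be an admissible subquotient of $H^i(\overline X,E)$, with $p\nmid2(\dim M+1)$. Then $H^2(G_{F,S},M(n))=0$ for all $n\ge i+3$.*

*Proof.* The local terms are dual to $H^0(F_v,M^\vee(1-n))$. At $v\mid p$ the Hodge–Tate weights show that this is zero. At $v\nmid p$ it is zero because the Frobenius weights of $H^i(\overline X)$ are at most $2i$, by alterations and the weight spectral sequence. □

**Remark:** Let $M$ come from a motive over a totally real field with Hodge numbers $\le1$. The sign condition follows from Hodge symmetry. So for large $p$ the only hypothesis is strong irreducibility.

**Corollary 1.3.3.** *Let $C$ be an elliptic curve over a totally real or CM field $F$. Let $p>k+2$ be a prime of good reduction, unramified in $F$ and in $\operatorname{End}(\overline C)\otimes\mathbb Q$. Then*
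$$H^2\big(G_{F,S},H^i(\overline C^k,\mathbb Q_p(n))\big)=0\quad\text{for all $i$ and all }n\ge i+3.$$

*Proof.* If $C$ has complex multiplication, adjoin its CM field. All constituents are then characters, which are admissible.

Otherwise the constituents are twists of $\operatorname{Sym}^jH^1(\overline C)$ with $j\le k$. They are strongly irreducible by Serre's theorem. Suppose one with $j>0$ extends to a totally real field. By Faltings's theorem $C$ is geometrically isogenous to its conjugate. Projectively, $c$ then acts through an antiholomorphic endomorphism of $C(\mathbb C)$, so it is not scalar. □

# 2 Proof of the main theorem

We keep the notation of 1.2 and derive a contradiction.

## 2.1 Selmer groups of twists

**Proposition 2.1.1.** *Let $V$ be any de Rham representation of $G_{K,S}$ and put $b=|S|\dim V$. Assume that $\chi(V_1)\le0$ for every subrepresentation $V_1$, and that $\chi(U)<-b$ for every constituent $U$ occurring more than once. Then there is an abelian extension $K'/K$ of odd degree with*
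$$h(V|_{G_{K'}})\le(b+1)[K':K].$$

Fix an odd prime $\ell$, prime to $S$ and unramified in $K$. Fix a wild inertia element $g_0$ above $\ell$ which generates the Galois group of the cyclotomic $\mathbb Z_\ell$-extension. We consider twists $U=V_1\otimes\eta\theta$. Here $V_1$ is a subquotient of $V$, $\eta\ne1$ is a character of that $\mathbb Z_\ell$-extension, and $\theta$ has $p$-power order and is unramified at $S$ and $\ell$.

The element $g_0$ acts on $U$ by an $\ell$-power root of unity $\zeta\ne1$. So every class in $H^1(K,U)$ or $H^1(K,U^\vee(1))$ has a unique cocycle vanishing at $g_0$, which we always use. The values of such a cocycle $\phi$ span a subrepresentation $U_\phi$. Since $g_0$ is central in the image of $U\oplus\varepsilon$, the values on the kernel of $U\oplus\varepsilon$ already span $U_\phi$.

Call $U$ *linked* if there are $\phi\in\operatorname{Sel}(U)$ and $y\in\operatorname{Sel}^*(U)$ whose spans are not orthogonal.

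**Lemma 2.1.2.** *Let finitely many such $U$ and $\epsilon>0$ be given. There is a cyclic $p$-extension of $K$, ramified only at one new place, with the following property. For all its characters $\theta$ outside a proportion $\epsilon$, and for each $U$, we have $h(U\otimes\theta)\le h(U)$, with strict inequality if $U$ is linked.*

*Proof.* Let $S'$ contain $S$, all ramified places and generators of the class group. For each linked $U$ choose $\phi$ and $y$. The local invariants of $y\cup\phi$ vanish, so $y\cup\phi=d\beta$ for a cochain $\beta$ with values in $E(1)$.

Let $G_1$ be the common kernel of all $U$ and $\varepsilon$. On $[G_1,G_1]$ the cocycles vanish and $\beta$ is a homomorphism, with
$$\pm\beta([g_1,g_2])=\langle y(g_1),\phi(g_2)\rangle-\langle y(g_2),\phi(g_1)\rangle.$$
Conjugating $g_1$ by $g_0$ multiplies the two terms by $\zeta^{-1}$ and $\zeta$. So this homomorphism is non-zero. Choose $g\in g_0[G_1,G_1]$ with $\beta(g)\ne0$ for all linked $U$. Note that $y(g)=\phi(g)=0$, and that $g$ fixes all $p$-power roots of $S'$-units.

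Choose places $q_k$ whose Frobenius elements tend to $g$. We may assume that there is a character $\vartheta_k:G_K\to\mathbb Z/p^k$ which is totally ramified at $q_k$, unramified elsewhere and split at $S'$. The representation $U$ and its twists by $\vartheta_k$ have no cohomology at $q_k$, even integrally, because $\zeta-1$ is a unit.

Fix a lattice $U^\circ$. Let $M$ be an $\mathcal O[\mathbb Z/p^k]$-module, with Galois action through $\vartheta_k$. Consider normalized cocycles in $U^\circ\otimes M$ which ramify only at $S$, at $q_k$ and where $U$ does, and which at $v\mid p$ lie in (de Rham cocycles in $U^\circ$)$\,\otimes M$. They form a functor $\operatorname{Hom}(X_k,M)$.

The $X_k$ are $\mathcal O[[T]]$-modules with boundedly many generators. Along a subsequence they converge, modulo each power of the maximal ideal, to a module $X$. The $\mathcal O$-rank of $X/TX$ is $h(U)$. So $\operatorname{rank}X\le h(U)$.

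Suppose that equality holds and $U$ is linked. Then $X_{(T)}$ is free. After scaling $\phi$, for each $i$ and large $k$ we get a cocycle $\phi+T\phi'$ modulo $(T^2,\varpi^i)$. The cochain $\psi=\phi'-\vartheta_k\phi$ satisfies $d\psi=\phi\cup\vartheta_k$. Scale $y$ so that $y$, $\beta$ and the local trivializations of $y$ are integral. Then
$$y\cup\psi+\beta\cup\vartheta_k$$
is a 2-cocycle with values in $\mathcal O/\varpi^i(1)$. Its invariants away from $q_k$ vanish, because $\vartheta_k$ splits at $S'$ and $y$ satisfies the dual local conditions. Its invariant at $q_k$ is a unit times $\beta(g)$. For large $i$ this contradicts reciprocity.

For $\theta$ of large order $p^j$, the specialization of $X$ at $\theta$ has the generic rank. For fixed $j$ and large $k$, that of $X_k$ has no larger rank, and its rank is $h(U\otimes\theta)$. Take $\vartheta_k\bmod p^j$ with $k\gg j\gg0$. □

*Proof.* (of 2.1.1) Let $\mathcal F$ consist of the repeated constituents of $V$ and of the subrepresentations having no repeated constituent as a quotient. This set is finite, since a constituent of multiplicity one occurs in a unique smallest subrepresentation.

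Suppose that no $V_1\otimes\nu$ with $V_1\in\mathcal F$ is linked, where $\nu=\eta\theta$. We claim that $h(V\otimes\nu)\le b$.

For a repeated constituent one of $h,h^*$ vanishes, so $h=0$ by (1). Let $0\ne\phi\in\operatorname{Sel}(V\otimes\nu)$, with span $V_1\otimes\nu$. It is a Selmer class for this span, since $V_1\otimes B_{\rm dR}$ is a direct summand of $V\otimes B_{\rm dR}$. It remains non-zero in every non-zero quotient of the span. Hence $V_1\in\mathcal F$. As $V_1\otimes\nu$ is not linked, $h^*(V_1\otimes\nu)=0$, and (1) gives $h(V_1\otimes\nu)\le b$. So $\operatorname{Sel}(V\otimes\nu)$ is a finite union of subspaces of dimension $\le b$. This proves the claim.

Start with the characters $\eta$ of order dividing $\ell^s$. We have $h(V\otimes\eta)=O(s)$. Indeed, over the $s$-th layer the field cut out by $V\bmod\varpi$ and $\mu_p$ has logarithmic discriminant $O(s\ell^s)$. Minkowski's bound gives the same estimate for the $p$-rank of its class group, hence for the Selmer group. And a character of order $\ell^s$ has at least a fixed multiple of $\ell^s$ conjugates over $E$.

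Now apply the lemma repeatedly, to all $V_1\otimes\nu$ with $V_1\in\mathcal F\cup\{V\}$ and $\eta\ne1$ obtained so far. At each step, apart from the exceptional characters, either the claim applies and its conclusion persists, or $\sum_{\mathcal F}h(V_1\otimes\nu)$ drops. So $O(s)$ steps suffice.

For the exceptional characters, reduction modulo $\varpi$ bounds $h$ in terms of $s$ alone. The characters with $\eta=1$ have proportion $\ell^{-s}$, and for them it gives $h=O(s)$. Take $s$ large and then $\epsilon$ small. The average of $h(V\otimes\nu)$ is then at most $b+1$. □

## 2.2 The adjoint representation

Let $\mathfrak g$ be $\mathfrak{sp}_N$ in case (R) and $\mathfrak{sl}_N$ in case (C), with $G_K$ acting through $\rho$. Regularity and oddness of $\rho$ give $\chi(\mathfrak g)=0$.

**Proposition 2.2.1.** *Every subrepresentation of $\mathfrak g$ has $\chi\le0$. Every repeated constituent has $\chi\le-d$.*

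*Proof.* Let $\mathfrak m$ be the block diagonal part of $\mathfrak g$. The blocks above the diagonal, each taken together with its mirror image, are as follows.

| block | entries | weight | Hodge–Tate weights |
|---|---|---|---|
| $\mathfrak a$ | $\operatorname{Hom}(1,W)$ | $w$ | positive |
| $\mathfrak b$ | $\operatorname{Hom}(\varepsilon^{-1},W)$ | $w-2$ | positive |
| $\mathfrak c$ | $\operatorname{Hom}(W',W)$ | $2w-2$ | positive |
| $\mathfrak k$ | $\operatorname{Hom}(\varepsilon^{-1},1)$ | $-2$ | $-1$ |

Denote the opposite blocks by $\mathfrak a^-$ and so on. Constituents of $\mathfrak a,\mathfrak b,\mathfrak c$ have $\chi\le0$, and those of their opposites have $\chi\ge0$. Moreover $\chi(\mathfrak k)=d$ and $\chi(\mathfrak k^-)=0$. The blocks $\mathfrak a$, $\mathfrak b$ and their opposites are irreducible; in case (C) this uses $W^c\not\cong W$.

We may assume that a Levi factor of the monodromy group is block diagonal. The nine weights are distinct because $w>4$. So every subrepresentation $V_1$ is the sum of its intersections with the blocks. The nilradical of the monodromy algebra contains $\mathfrak a$ and $\mathfrak k$ by 1.2.2. Hence it equals $\mathfrak n=\mathfrak a+\mathfrak b+\mathfrak c+\mathfrak k$, and $[\mathfrak n,V_1]\subset V_1$.

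By Sen's theorem [Se] and regularity, the connected monodromy group has one-dimensional weight spaces on $W$. This has two consequences.

- The tensor product of $W$ with a strongly irreducible representation is multiplicity free.
- Every constituent of $\operatorname{End}W$ contains non-zero diagonal matrices. It is therefore stable under transposition for the contravariant form. So its Hodge–Tate weights are symmetric about $0$ and include $0$.

Thus a repeated constituent of $\mathfrak g$ is trivial or, in case (C), induced from a constituent of $\operatorname{End}W$. Both kinds have $\chi\le-d$. The symmetry also gives
$$\chi(V_1\cap\mathfrak m)\le\tfrac12\sum_{v\mid\infty}\dim\mathfrak m^{c_v=-1}.$$
Finally, $\chi(\mathfrak b^-)\ge d$; in case (R) this is the sign condition. We distinguish three cases.

1. $V_1$ meets $\mathfrak b^-+\mathfrak c^-$. Taking brackets with $\mathfrak n$ shows that it contains $\mathfrak b^-$, $\mathfrak a^-$, $\mathfrak m$ and $\mathfrak n$. Hence $\chi(\mathfrak g/V_1)\ge0$.

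2. $V_1$ does not meet $\mathfrak b^-+\mathfrak c^-$ but contains $\mathfrak a^-$. Then it contains $\mathfrak n$ and the hyperplane $[\mathfrak a,\mathfrak a^-]$ of $\mathfrak m$. Hence $\chi(\mathfrak g/V_1)\ge\chi(\mathfrak b^-)-d\ge0$.

3. $V_1\subset\mathfrak k^-+\mathfrak m+\mathfrak n$. If $V_1\subset\mathfrak a+\mathfrak b+\mathfrak c$, we are done. Otherwise $V_1\supset\mathfrak b+\mathfrak c$, so
$$\chi(V_1)\le\chi(V_1\cap\mathfrak m)+d+\chi(\mathfrak b)+\chi(\mathfrak c).$$
In case (R), let $c_v$ have signature $(a,b)$ on $W$. The place $v$ contributes at most $ab+1-b-ab\le0$. In case (C) it contributes at most $m^2/2+1-m-m(m-1)/2$, which is $\le0$ for $m\ge2$. For $m=1$ the first term can be dropped, since $\mathfrak m$ has no negative weights. □

## 2.3 Deformation of $\rho$

At $v\mid p$ filter $\rho$ by increasing Hodge–Tate weights, with graded pieces $W',1,\varepsilon^{-1},W$. Consider the rigid space of lifts near $\rho$ with the following properties. They are unramified outside $S$ and have the multiplier and determinant of $\rho$. They carry nearby filtrations at $p$, whose graded pieces are character twists of crystalline representations with the original weights. This is a closed condition by [Ks].

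For each $\tau:K\to E$ let $t(\tau)=(t_1,t_2,t_3,t_4)$ be the Sen weights of the characters twisting $W,1,\varepsilon^{-1},W'$. In case (R) we have $t_4=-t_1$ and $t_3=-t_2$. In case (C) we have $mt_1+t_2+t_3+mt_4=0$. So $t(\tau)$ ranges over a space of dimension $e=2$, respectively $e=3$.

Call a point *full* if the Zariski closure of its image contains $\mathrm{Sp}_N$, respectively $\mathrm{SL}_N$.

**Theorem 2.3.1.** *After a totally real extension of $K$ of odd degree, every small affinoid neighbourhood of $\rho$ has an irreducible component $Z\ni\rho$ whose full points do not lie in a countable union of proper closed analytic subsets.*

*Proof.* Pass to a high layer of the cyclotomic $\mathbb Z_p$-extension, so that $|S|/d$ is small. Then apply 2.1.1 and 2.2.1. We may now assume that $|S|/d$ and $h(\mathfrak g)/d$ are as small as we please.

Let $Z$ be any component through $\rho$, and let $f$ be the dimension of the flag variety of $\mathfrak g$. Crystalline deformation spaces are smooth. The local Euler characteristic formula for the nilradical then shows that every component of the local space at $v\mid p$ has dimension $\ge[K_v:\mathbb Q_p](f+e)$. Each infinite place has $\dim\mathfrak g^{c_v}=f$. The usual presentation of the global deformation ring over the local ones gives
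$$\dim Z\ge ed-O_N(|S|).$$

A first order deformation with $t=0$ is an iterated extension of de Rham representations with increasing weights, so it is de Rham. Hence the fibre of $t$ at $\rho$ has dimension at most $h(\mathfrak g)+N^2$. We conclude that the generic corank of $t:Z\to\mathbb A^{ed}$ is less than $(d-1)/2$.

Suppose that $z\in Z$ is reducible on $G_F$. As $z$ is close to $\rho$, its subrepresentation is close to a step of the composition series of $\rho$. Transfer its determinant to $G_K$. Up to constants and a common factor, the Sen weights of this character are either $m(t_1-t_4)$ for all $\tau$, or $m(t_1-t_4)+t_2-t_3$ for all $\tau$.

The Sen weights of characters of $G_K$ span a space of dimension at most $1+(d-1)/2$, by Waldschmidt's bound for the Leopoldt defect [Wa]. So $t(z)$ lies in one of two subspaces of codimension $\ge(d-1)/2$. Hence the general point of $Z$ is irreducible.

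An irreducible $z$ near $\rho$ is strongly irreducible. Otherwise, having distinct Sen weights, it is induced. On a fixed open normal subgroup of $G_{F,S}$ it is then a sum of several conjugate representations. This property would pass to the limit $\rho^{\rm ss}$, in which $W$ occurs only once.

Since the corank is less than $d$, some $t(\tau)$ is generically submersive. By Baire's theorem it suffices to show that $z$ is full if it is irreducible and the $e$ coordinates of $t(\tau)$ are, together with $1$, linearly independent over $\mathbb Q$.

By Sen's theorem the monodromy algebra of such a $z$ contains the whole $e$-dimensional space of matrices $\operatorname{diag}(t_1^{(m)},t_2,t_3,t_4^{(m)})$. An irreducible semisimple Lie algebra containing $\operatorname{diag}(1,-1,0,\dots,0)$ is $\mathfrak{sl}_N$, $\mathfrak{so}_N$ or $\mathfrak{sp}_N$ ([Kz2] 1.2). In case (R) this gives $\mathfrak{sp}_N$. In case (C) the general matrix above has non-symmetric spectrum, which gives $\mathfrak{sl}_N$. □

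## 2.4 End of proof

*Proof.* (of 1.3.1 a)) Suppose that $\xi$ exists for $W=V^\vee(1)$, and take $Z$ as above. In case (R) choose a CM extension $F/K$, split at $p$ and not contained in $K(\zeta_p)$, and regard the points of $Z$ as polarized representations. The untwisted graded pieces of $z\in Z$ lie on the same crystalline components as those of $\rho$, so they are potentially diagonalizable.

By theorem C.1.1, for every full $z$ there are CM fields $M\supset L$ and an algebraic character $\Theta$ of $G_M$ such that
$$X_z=\operatorname{Ind}_M^L(z\otimes\Theta),$$
together with its twisting characters, is a point of an ordinary Hecke algebra of some level.

There are countably many choices of $M$, $L$, $\Theta$ and the level. For each choice the condition on $z$ is closed and analytic. By 2.3.1 one choice works for all of $Z$, and in particular for $\rho$. The twisting characters of $\rho$ are trivial. By the control theorem (B.1), $X_\rho^{\rm ss}$ belongs to a classical automorphic representation of a definite unitary group.

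By base change and the description of the discrete spectrum, $X_\rho^{\rm ss}$ is a sum of representations $r\otimes(1\oplus\varepsilon^{-1}\oplus\dots\oplus\varepsilon^{1-s})$. Here $r$ is pure, and each string of weights is centred at the weight of $X_\rho$. Relative to that centre, the constituents of $X_\rho$ have weights $\pm1$ and $\pm(w-1)$. A string containing $w-1$ also contains $w-3$. This is impossible, since $w>4$. □

# A Families with prescribed local behaviour

We join given representations by a family which ramifies only at $S$ and at Taylor–Wiles primes.

## A.1 The statement

In appendices A and B, $L$ is a CM field with $\zeta_p\notin L$, and $d=[L^+:\mathbb Q]$. We assume $4\mid n$ and $p\nmid n$. All multipliers are $\varepsilon^{1-n}$. The places of $S$ split in $L$, and we fix a place of $L$ above each, with group $G_v$.

Let $A$ be a complete noetherian local $\mathcal O$-algebra, with maximal ideal $\mathfrak m$ and one or two marked $\mathcal O$-points. Let $I$ be the ideal of these points. We are given a polarized $r_0:G_{L^+,S}\to\mathcal G_n(A/I)$ with reduction $\bar r$, and lifts $r_v:G_v\to\mathrm{GL}_n(A)$ of its restrictions at $S$.

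Let $\delta(\Phi)$ be a fixed power, chosen in B.4, of the discriminant of the characteristic polynomial of $\Phi$.

**Definition A.1.1.** *A* test of type I *is an element $\gamma\in G_L^0$ with an eigenvalue $\alpha$ of $\bar r(\gamma)$ of multiplicity prime to $p$. Its test matrix is the projector $e_\alpha(\gamma)$ onto the generalized eigenspace. A* test of type II *is an element $\gamma\in G_L^0$ with $\delta(\gamma)\ne0$ at each marked point. Its test matrices are the $\delta(\gamma)\gamma^i$, $0\le i<n$.*

We make the following assumption. If tests of type I suffice for it, we use only those.

**(H)** Some element of $\bar r(G_L^0)$ has two distinct eigenvalues. At each marked point the test matrices span $M_n(E)$.

Let $Q$ be a set of split places, each labelled by a test. A *datum* over a ring is a polarized $r$ unramified outside $S\cup Q$, with framings $a_v\in\mathrm{GL}_n$ for $v\in S$. At $q\in Q$ we require that Frobenius $\Phi_q$ and a generator $\Sigma_q$ of $p$-inertia satisfy
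$$\Sigma_q=1+s_q\,e_\alpha(\Phi_q)\quad\text{(type I)},\qquad\Sigma_q=1+\delta(\Phi_q)\,g_q(\Phi_q)\quad\text{(type II)}.$$
The scalar $s_q$ and the polynomial $g_q$, of degree $<n$, are part of the datum.

**Theorem A.1.2.** *After a base change in which $S$ splits completely, there are sets $Q_k$ of constant size and data over $A/\mathfrak m^kI$ with the following properties. The norms of the places in $Q_k$ tend $p$-adically to $1$, and their Frobenius elements tend to the labelling tests. The data reduce to $r_0$ modulo $I$, the $s_q$ and $g_q$ vanish modulo $I$, and $a_v^{-1}r|_{G_v}a_v=r_v$.*

## A.2 A uniform bound

Let $\Gamma\subset\mathcal G_n(A)\times\mathbb Z_p^\times$ be the closed subgroup generated by

- lifts, with the right multiplier, of finitely many generators of the image of $r_0\times\varepsilon$;
- the images of the $r_v\times\varepsilon$;
- the matrices $1+aE_{ij}$ for all $i,j$, where $a$ runs through generators of $I$.

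It is topologically finitely generated. Tests make sense in $\Gamma$. Let $\Gamma_I$ be the kernel of reduction modulo $I$.

**Lemma A.2.1.** *Let $\mathfrak p$ be a prime of dimension one, with residue field $k$. The test matrices span $M_n(k)$, and $H^0(\Gamma,\operatorname{ad}_k(1))=0$. A continuous cocycle $\phi$ in $\operatorname{ad}_k(1)$ with $\operatorname{tr}(a\,\phi(\gamma))=0$ for all tests $\gamma$ and their matrices $a$ is a coboundary.*

*Proof.* Let $\mathfrak p\supset I$. Multiplying tests by $\Gamma_I$ shows that $\phi$ vanishes on $\Gamma_I$. The $p$-adic Lie group $\Gamma/\Gamma_I$ is reductive and acts semisimply. No open subgroup has invariants in $\operatorname{ad}(1)$, since the constituents of an irreducible representation are conjugate and so cannot differ by $\varepsilon$. Hence $H^0=H^1=0$.

Let $\mathfrak p\not\supset I$. The group $\Gamma'=\overline{[\Gamma_I,\Gamma_I]}$ is Zariski dense in $\mathrm{SL}_n$ over $k$. By (H) there is a test $(\gamma_0,\alpha)$ of multiplicity $j<n$. The conjugates of its projector span $M_n(k)$.

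Let $H$ be the Zariski closure of the pairs $(g,X)=(\gamma,\phi(\gamma))$, $\gamma\in\Gamma'$. The kernel of $H\to\mathrm{SL}_n$ on geometric points is $0$ or $\mathfrak{sl}_n$. For $g$ with distinct eigenvalues let $e_1,\dots,e_n$ be its projectors. The tests in $\gamma_0\Gamma'$ show that
$$\prod_{|J|=j}\ \sum_{i\in J}\operatorname{tr}(e_iX)=0\quad\text{on }\gamma_0H.$$
This excludes the kernel $\mathfrak{sl}_n$. So $\gamma_0H$ is purely inseparable over a coset of $\mathrm{SL}_n$, and the eigenvalues have monodromy $\mathfrak S_n$ over it. Thus every factor vanishes. As $0<j<n$ and $p\nmid j$, all $\operatorname{tr}(e_iX)$ vanish, and so does $\operatorname{tr}(gX)$.

It follows that the algebra spanned by $H$ in $M_n(\bar k[\epsilon])$ does not contain $\epsilon M_n$. It is therefore a matrix algebra, and $\phi|_{\Gamma'}$ is a coboundary by Skolem–Noether.

So we may assume that $\phi$ has scalar values. Every element of the analogue of $G_L^0$ in $\Gamma$ is a test of type I, so $\phi$ vanishes on that subgroup. The quotient is abelian. It acts non-trivially on the scalars in $\operatorname{ad}(1)$, because $\zeta_p\notin L$. This finishes the proof. □

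Let $\Gamma_k$ be the image of $\Gamma$ modulo $\mathfrak m^kI$. Let $G$ be a profinite group surjecting onto $\Gamma_k$ and $J$ a finite $A/\mathfrak m^k$-module. Let $\mathcal S(G,J)\subset H^1(G,\operatorname{ad}\otimes J^\vee(1))$ be the subgroup cut out by all tests.

**Lemma A.2.2.** *There is an integer $b$, depending only on $\Gamma$ and $I$, such that $\mathfrak m^b$ kills $\mathcal S(G,J)$ and $H^0(G,\operatorname{ad}\otimes J^\vee(1))$, and such that for $l\le k$ the maps*
$$\mathfrak m^iI/\mathfrak m^{i+l}I\to\mathfrak m^{i-b}I/\mathfrak m^{i+l-b}I$$
*induce zero on $\mathcal S(G,-)$.*

*Proof.* First let $G=\Gamma$. Generators of $\Gamma$, the cocycle relations and the tests give a complex $C_2\to C_1\to C_0$ of finite free $A$-modules. The groups $H_1(C\otimes J)$ and $H_0(C\otimes J)$ are dual to the two groups in question. By A.2.1 the complex is split exact in degrees $0$ and $1$ on the punctured spectrum. This gives the annihilation.

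By Artin–Rees, $H_*(C\otimes\mathfrak m^iI)\to H_*(C\otimes\mathfrak m^{i-b'}I)$ vanishes in these degrees for some $b'$. The long exact sequence gives the second assertion with $2b'$.

In general let $G_1=\ker(G\to\Gamma_k)$, and let $\mathcal T$ be the $A$-span of the test matrices. Restriction maps $\mathcal S(G,J)$ to $\operatorname{Hom}(G_1,(\operatorname{ad}/\mathcal T\otimes J)^\vee)$, with kernel inside $\mathcal S(\Gamma,J)$. The module $\operatorname{ad}/\mathcal T$ has finite length, so it suffices to increase $b$ by that length. □

## A.3 Proof of theorem A.1.2

*First approximation.* We lift $r_0\times\varepsilon$, after base change, to a surjection onto $\Gamma_{2b+1}$ with the prescribed restrictions at $S$. Surjectivity is ensured by prescribing Frobenius elements at finitely many further places. Add these to $S$ for the moment.

We climb a chief series of the finite $p$-group $\ker(\Gamma_{2b+1}\to\Gamma/\Gamma_I)$. Let $Y$ be a factor. The embedding problem is locally solvable everywhere. By Poitou–Tate duality, the obstruction to solving it with the given restrictions is a functional on the classes in $H^1(L^+,Y^\vee(1))$ which are trivial outside $S$.

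These classes are inflated from the field cut out by $Y^\vee(1)$. Take a cyclic extension of degree $p$, disjoint from that field and split at $S$. Corestriction acts on such classes as multiplication by $p$, so the obstruction dies. A further base change, split at $S$, removes the new ramification.

*The primes.* Write $G=G_{L^+,S}$ for the new field. All cocycles with $\mathfrak m^{b+1}J=0$ factor through one finite quotient of $G$. So finitely many tests cut out $\mathcal S(G,J)$ for all these $J$. Let $Q_k$ consist of places whose Frobenius elements approximate these tests. Their norms are so close to $1$ that the tame relation, in the rings used below, only says that $\Phi_q$ and $\Sigma_q$ commute.

*Successive approximation.* Lifting a datum through a square-zero ideal $J$, with the $r_v$ prescribed, is governed by the complex
$$\mathcal K(J)=\operatorname{Cone}\Big(C(G_{L^+,S\cup Q},\operatorname{ad}\otimes J)\oplus\bigoplus_QC_q\otimes J\to\bigoplus_{S\cup Q}C(G_v,\operatorname{ad}\otimes J)\Big)[-1].$$
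Here $C_q$ is the two-term complex of conjugations and of variations of $(\Phi_q,s_q)$ or $(\Phi_q,g_q)$. These can be lifted freely. The obstruction lies in $H^2(\mathcal K(J))$ and is functorial in $J$.

Let $\mathfrak m^{b+1}J=0$. By duality $H^2(\mathcal K(J))=\mathcal S(G,J)^\vee$. Indeed, orthogonality to the variations of $\Phi_q$ makes a class unramified at $q$, and orthogonality to those of $s_q$ or $g_q$ imposes the test. Likewise $H^3$ is dual to $H^0(G,\operatorname{ad}\otimes J^\vee(1))$. Thus
$$\mathfrak m^b\text{ kills }H^2(\mathcal K(J))\text{ and }H^3(\mathcal K(J)).\tag{2}$$

Suppose that we have a datum modulo $\mathfrak m^iI$ with $i\ge2b+1$. Its obstruction to lifting modulo $\mathfrak m^{i+b+1}I$ maps to zero under the map of A.2.2. So its reduction modulo $\mathfrak m^{i-b}I$ lifts modulo $\mathfrak m^{i+1}I$. Nothing changes modulo $\mathfrak m^{b+1}I$, and we continue until $i=k$. □

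# B Patching

## B.1 Ordinary forms

Assume that $L/L^+$ is unramified at all finite places. We use the definite unitary group in $n$ variables which is quasi-split at those places. Its automorphic representations have base changes which are sums of conjugate self-dual discrete representations. Regular algebraic conjugate self-dual cuspidal representations descend to it ([La] 5.3, 5.4). The associated Galois representations satisfy local-global compatibility, and the cuspidal ones are pure at every place ([BLGGT] 2.1, [Ca]).

Fix regular Hodge–Tate weights $\lambda$ and a parabolic $P$ of type $(n_1,\dots,n_l)$. Cut $\lambda$, in increasing order, into batches of sizes $n_i$. We assume that at each $v\mid p$ the batches lie in disjoint intervals independent of the embedding. Put
$$\Lambda=\mathcal O\Big[\Big[\prod_{v\mid p}(\mathcal O_{L_v}^\times/\text{torsion})^l\Big]\Big].$$
A choice of uniformizers gives universal characters $\kappa_i$ of $G_v$.

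**Definition B.1.1.** *A pair $(r,\kappa)$, with $\kappa$ a point of $\Lambda$, is $P$-ordinary if each $r|_{G_v}$ has a filtration such that $\operatorname{gr}_i\otimes\kappa_i^{-1}$ is crystalline with the $i$-th batch of weights.*

For small tame level $U$, Hida theory ([Hi]; [Ge] for the Borel) gives a Hecke module $M(U)$, finite free over $\Lambda$. The *control theorem* identifies its fibre at an algebraic $\kappa$ preserving the order of the batches with the $P$-ordinary classical forms of that weight. This includes $\kappa=1$. A point $(r,\kappa)$ of its Hecke algebra is called *$p$-adically automorphic*.

A crystalline automorphic representation is $P$-ordinary exactly when its Galois representation is, by local-global compatibility and weak admissibility. Crystalline points are Zariski dense in the Hecke algebra.

Let $\bar r$ be trivial at $v\mid p$. Let $R_v$ be the Zariski closure of the $P$-ordinary pairs in the lifting ring over $\Lambda_v$. For $v\nmid p$ let $R_v$ be the reduced $\mathcal O$-flat lifting ring. It is equidimensional of dimension $n^2+1$, and regular at pure points.

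Let $J_i\subset\Lambda[[G_v]]$ be the annihilator of all $T\otimes\kappa_i$, where $T$ is a crystalline lattice with weights in the $i$-th interval. The product $J_1\cdots J_l$ kills every $P$-ordinary pair. Conversely, a pair which it kills has a filtration with $\operatorname{gr}_i\otimes\kappa_i^{-1}$ crystalline in the $i$-th interval, because a limit of torsion crystalline representations of bounded weights is crystalline [Li]. Such a pair is $P$-ordinary in each of two cases:

- **(i)** it is close to a $P$-ordinary pair with $\kappa=1$ (compare Sen weights);
- **(ii)** $P$ is the Borel, and its inertial characters are distinct and are the prescribed ones.

**Lemma B.1.2. a)** *At a pure crystalline $P$-ordinary point with $\kappa=1$, the ring $R_v[1/p]$ is regular of dimension $n^2+[L_v:\mathbb Q_p](n(n-1)/2+l)$.*

**b)** *Let $[L_v:\mathbb Q_p]>n^2$. The $P$-ordinary pairs whose $\operatorname{gr}_i\otimes\kappa_i^{-1}$ lie on given crystalline components are contained in one irreducible closed subset of $\operatorname{Spec}R_v$.*

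*Proof.* Let $\mathcal Y$ be the rigid space of pairs with their filtration. Each component has at least the stated dimension. Where all $H^2(G_v,\operatorname{Hom}(\operatorname{gr}_j,\operatorname{gr}_i))$ with $i<j$ vanish, $\mathcal Y$ is smooth of that dimension. At the point in a) these groups vanish and the filtration is unique, also infinitesimally. With (i) this proves a).

If one of these groups is non-zero, $\kappa_i/\kappa_j$ has integral Sen weights. This costs $[L_v:\mathbb Q_p]$ dimensions and gains at most $n^2$. So the smooth locus just described is dense. For given crystalline components it is connected: move the filtration to the standard one by $\mathrm{GL}_n(\mathcal O)$, contract the extension classes by a cocharacter, and then move in the irreducible space of graded pieces. □

## B.2 Passage to the limit

Take the sets $Q_k$ of A.1.2.

At a place of type I we use the level of [T1]. Take the parahoric of type $(n-j,j)$, where $j$ is the multiplicity of $\alpha$. Take the kernel of the $p$-part of the determinant on the second block, and localize where the Satake parameters of that block reduce to $\alpha$.

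A contributing local representation has cuspidal support in two residually disjoint sets, and the norm of $q$ is $1$ modulo $p$. So it is an irreducible induction $\pi_1\times(\pi_2\otimes\theta\circ\det)$ with $\pi_1,\pi_2$ unramified, and it contributes one dimension. Hence the relation of type I holds, and the diamond coinvariants have the same rank and eigenvalues as $M(U)$.

At a place of type II we use the kernel of the map from the Iwahori subgroup to the $p$-part of the finite torus.

Localize at $\bar r$. The resulting modules are free over the group rings of the diamond operators. Let $S_\infty$ be the power series ring over $\Lambda$ in the
$$\varrho=|Q^{\rm I}|+n|Q^{\rm II}|$$
diamond variables, and $\mathfrak n$ its maximal ideal. Let $M_k$ be the module at level $Q_k$, reduced modulo $\mathfrak n^k$. We may assume that it is free over $S_\infty/\mathfrak n^k$.

The Galois groups through which lifts of $\bar r$ factor have boundedly many generators. Write them as quotients of one free profinite group. Let $D$ be the ring of determinants [Ch], over $\Lambda$, of its subgroup of index two. The Hecke algebras are quotients of $D$.

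Let $R_{\rm loc}=\widehat\bigotimes_SR_v$. Let $R_k$ classify the data for $Q_k$ whose framed restrictions are points of $R_{\rm loc}$. Along a subsequence all objects with boundedly many generators stabilize modulo each power of the maximal ideal. We obtain limits $T_\infty$ of the Hecke algebras and $R_\infty$ of the $R_k$. Theorem A.1.2 gives a map $R_\infty\to A$.

**Lemma B.2.1.** *At any quotient of $A$ which is a discrete valuation ring, the tangent space of $R_\infty$ over $R_{\rm loc}$ has rank $g=n^2+\varrho-dn(n-1)/2$.*

*Proof.* The complexes $\mathcal K$ converge to a perfect complex over this ring. By (2), its $H^2$ and $H^3$ are torsion. The Euler characteristic formulae give the rank of $H^1$. The choice of a basis adds $n^2$. □

**Lemma B.2.2.** *Let $y$ be a framed polarized representation of the free group which lifts $\bar r$, is absolutely irreducible, and has its determinant in $\operatorname{Spec}T_\infty$.*

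**a)** *If $y$ is a $\overline{\mathbb Q}_p$-point, it satisfies every identity in the group algebra which holds for the automorphic representations of level $Q_k$, up to an error tending to $0$.*

**b)** *Near $y$, the space of such representations is smooth over $\operatorname{Spec}T_\infty$ (with reduced structures) of relative dimension $n^2(|S|+1)$. Each component $T$ of $\operatorname{Spec}T_\infty$ through the image of $y$ is dominated by a component through $y$ of dimension $\dim T+n^2(|S|+1)$.*

*Proof.* a) If $u$ is such an identity, then $\operatorname{tr}y(u\gamma)$ is small for all $\gamma$. By irreducibility $y(u)$ is small.

b) Consider the scheme of finite type over $T_\infty$ of tuples of matrices with the given determinant. Over the irreducible locus it is a $\mathrm{PGL}_n$-torsor [Ch]. The determinant is conjugate self-dual and its sign is locally constant, so the polarizations form a $\mathbb G_m$-torsor. Our space is the completion of this scheme at $\bar r$, with framings added. Now use the dimension formula and excellence. □

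By a), a point $y$ satisfying (i) or (ii), with $\delta(\Phi_q)\ne0$ and $\Sigma_q$ close to $1$ at the places of type II, is a point of $R_\infty$. We also note that
$$\dim R_{\rm loc}+g=\dim S_\infty+n^2(|S|+1)\tag{3}$$
on the components which occur below.

## B.3 Change of monodromy

**Theorem B.3.1.** *Let $r_1$ be ordinary and cuspidal automorphic, and let it satisfy (H) with tests of type I. Prescribe Jordan types at finitely many places prime to $p$, equal at conjugate places, and the trivial type elsewhere. After base change there is an ordinary cuspidal automorphic $r_2$ with the same semisimplified reduction and these monodromy types. Its monodromy group contains $\mathrm{SL}_n$, and its weights are as widely spaced as we like.*

*Proof.* Let $P$ be the Borel. By base change arrange that $S$ consists of

- places above $p$ of large degree, at which $\bar r$ is trivial;
- a set $R$ of places with norm congruent to $1$ modulo a high power of $p$, at which $\bar r$ is trivial and $r_1$ is unipotent on inertia;
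- one place $v_1$ with norm $\not\equiv1\bmod p$, at which $r_1$ is unramified and the level is small.

The rings $R_v$ for $v\mid p$ are geometrically irreducible ([T2] 3.14).

At $v\in R$ we use Iwahori level, either with trivial character or with a tuple $\chi$ of distinct characters of $p$-power order. The corresponding quotients $R_v^1$ and $R_v^\chi$ have the same special fibre. The second is irreducible. Each generic point of the special fibre lies on a unique component of the first ([Ta] 3.1, [ACC] 6.2.16–17).

At $v_1$, the generic point of the special fibre of the unramified component lies on no other component, since there no ratio of Frobenius eigenvalues equals the norm of $v_1$.

Apply A.1.2 with $A=\mathcal O[[T]]$, $I=(T)$ and constant $r_v$. The limits $M_\infty^1$ and $M_\infty^\chi$ are finite free over $S_\infty$ and agree modulo $\varpi$. Let $\mathcal A^1$ and $\mathcal A^\chi$ be the preimages of their supports among the framed representations. By B.2.2 and (ii), their components through absolutely irreducible points lie in $\operatorname{Spec}R_\infty$ and have the dimension (3).

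Consider the images of the primes $(T)$ and $(\varpi)$ of $A$. By B.2.1 and the Jacobian criterion, the local ring of $R_\infty$ at each of them is a quotient of a ring $B$ which is flat with regular fibres over $R_{\rm loc}$, and whose dimension corresponds to (3). So $\mathcal A^1$ and $\mathcal A^\chi$ are unions of components of $\operatorname{Spec}B$.

At $(T)$ every component contains the fibre over the point of $R_{\rm loc}$, hence the image of $\operatorname{Spec}A$. So $\mathcal A^1$ has a component through $(\varpi)$. It is unramified at $v_1$, because $r_1$ is pure.

The point $(\varpi)$ lies over the closed point of $R_{\rm loc}$. The normalization of a component of $R_{\rm loc}$ is local with the same residue field, so its base change to $B$ is local and normal. Hence the components of $B$ correspond to those of $R_{\rm loc}$.

Now Taylor's argument applies. Comparing special fibres, $\mathcal A^\chi$ contains the unique component of type $\chi$ which is unramified at $v_1$. Comparing again, $\mathcal A^1$ contains all unipotent components which are unramified at $v_1$.

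Choose one with the prescribed generic Jordan types. It dominates a component of $\operatorname{Spec}T_\infty$ which is finite and surjective over $S_\infty$. On a dense open subset of that component, the local representations away from $p$ are smooth points of the prescribed type. There $\operatorname{ad}^0$ is also absolutely irreducible, since it is so at $(\varpi)$.

Pick a point of this subset above a widely spaced algebraic weight and a diamond character of finite order. It is a $p$-adic limit of classical eigenvalue systems of levels $Q_k$. All the conditions are open, so one of these systems satisfies them. Its inertia groups at $Q_k$ act through finite quotients. Its projective image is infinite and irreducible on $\operatorname{ad}^0$, hence Zariski dense. □

## B.4 The lifting theorem

**Theorem B.4.1.** *Let $(r,\kappa)$ and $(r',1)$ be $P$-ordinary polarized representations with the same reduction, which together satisfy (H). Let $r'$ be cuspidal automorphic and crystalline. Assume that for every $v\in S$ they lie on a common component of $\operatorname{Spec}R_v$. Then $(r,\kappa)$ is $p$-adically automorphic after a base change.*

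*Proof.* Let $A$ be the power series ring in one variable over the completed tensor product of these components. It is a domain. Mark the two points, giving the variable the values $0$ and $\varpi$, and apply A.1.2. The difficulty is that the $M_k$ now have unbounded rank. We cut out a part with boundedly many generators.

*Step 1.* Let $q$ be of type II. Modulo $\mathfrak n^k$, the quadratic relations of the local Hecke algebra [V] become $T_\sigma^2=1$. So $(\mathbb Z_p^n\times\mathbb Z^n)\rtimes\mathfrak S_n$ acts on $M_k$. Write $1+s_{q,i}$ and $U_{q,i}$ for the generators of the two lattices. By local-global compatibility, $\Sigma_q^a\Phi_q^b$ has characteristic polynomial
$$\prod_i\big(X-(1+s_{q,i})^aU_{q,i}^b\big).\tag{4}$$

Let $e_q$ be the sum of the elements of $\mathfrak S_n$. Where the discriminant is invertible, $\mathbb Z[U]$ is Galois over its invariants. So, with a suitable power in the definition of $\delta$,
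$$\delta_q:=\delta(\Phi_q)=\sum_ja_j\,e_q\,b_j,\qquad a_j,b_j\in\mathbb Z[U_{q,1},\dots,U_{q,n}].\tag{5}$$
Put $e=\prod e_q$ and $\delta=\prod\delta_q$, and let $\mathfrak S$ be the product of the symmetric groups.

The $\mathfrak S$-coinvariants of $M_k/\mathfrak n$ have bounded dimension. Indeed, their dual consists of forms fixed by all simple reflections. As $p$ is odd, these are invariant under all minimal parahorics, hence spherical.

*Step 2.* Let $D'$ arise from $D$ by adjoining the diamond variables, the $U_{q,i}$, and power series variables $t_{q,i}$ with $s_{q,i}=\delta_qt_{q,i}$. Let $S'$ be $S_\infty$ with the $s_{q,i}$ replaced by the $t_{q,i}$, and $\mathfrak n'$ its maximal ideal. Put
$$M_k'=M_k[[t]]/(s_{q,i}-\delta_qt_{q,i},\ \mathfrak n'^k),\qquad N_k=D'\cdot eM_k\subset M_k'.$$
The module $M_k'$ is free over $S'/\mathfrak n'^k$, since $(s,t)\mapsto(s-\delta t,t)$ is a change of variables. By (5), $\delta M_k'\subset N_k$.

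For $x\in M_k$, (5) also gives
$$e(s_{q,i}x)=\sum_j\Big(\sum_{\sigma\in\mathfrak S_n}\sigma(t_{q,i}a_j)\Big)e(b_jx)\in\mathfrak n'N_k.$$
By step 1 and Nakayama's lemma, the $N_k$ have boundedly many generators over $D'$. Let $N_\infty$ be their limit.

*Step 3.* Let $\mathfrak t=\ker(S'\to\Lambda)$. The kernel of $N_k/\mathfrak t\to M_k'/\mathfrak t$ is killed by $\delta$. The image is generated by forms spherical at the places of type II. So a point of $\operatorname{Supp}N_\infty$ with $\mathfrak t=0$ and $\delta\ne0$ is $p$-adically automorphic.

*Step 4.* Let $x'$ be a point of $D'$ above $r'$ with $\mathfrak t=0$, and let $\mathfrak p\subset S'$ be the prime below it. We claim that $\operatorname{Supp}N_\infty$ has dimension at least $\dim S'-1$ at $x'$.

By step 3, $N_\infty/\mathfrak p$ has finite length at $x'$. By Hilbert–Samuel theory it suffices to show that $S'_{\mathfrak p}/\mathfrak p^j$ acts faithfully on $(N_\infty/\mathfrak p^j)_{x'}$ for all $j$. Suppose that $ufN_\infty\subset\mathfrak p^jN_\infty$, with $f\in S'\smallsetminus\mathfrak p^j$ and $u(x')\ne0$.

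Let $\mathfrak i_k$ be the annihilator of the image of $N_k$ in $M'_k/\mathfrak p$. Then $D'/\mathfrak i_k$ has boundedly many $\mathcal O$-generators, and $(\delta\mathfrak i_k)^j$ kills $M_k'/\mathfrak p^j$. So the image of $\delta^jN_k$ in $M_k'/\mathfrak p^j$ is a quotient of $N_k$ with boundedly many $\mathcal O$-generators. It follows that $uf\delta^{j+1}$ kills $M_k'/(\mathfrak p^j,\varpi^i)$, where $i\to\infty$ with $k$.

By freeness, $\varpi^au\delta^{j+1}$ kills $M_k'/(\mathfrak p,\varpi^i)$ for a fixed $a$. So do its conjugates under $\mathfrak S$, and these have no common zero above $r'$ with $\mathfrak t=0$. Hence a fixed power of $\varpi$ kills, modulo $\varpi^i$, a primitive eigenform belonging to $r'$. This is absurd.

*Step 5.* Near $x'$ the determinant determines the other coordinates, by (4). By B.2.2 and (i), the framed representations above the analytic germ of $\operatorname{Supp}N_\infty$ are points of $R_\infty$. By step 4 they form a germ whose dimension is at least that given by (3). By B.1.2 a) and B.2.1, the tangent space of $R_\infty$ is no larger. So they fill a neighbourhood of $r'$ in the rigid space of $R_\infty$.

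Let $A'$ be a finite extension domain of $A$ containing the eigenvalues $U_{q,i}$. Setting $t_{q,i}=g_q(U_{q,i})$ defines a map $D'\to A'$. The annihilator of $N_\infty$ vanishes near a point of $A'$ above $r'$, hence in $A'$. At a point above $r$ we have $\mathfrak t=0$ and $\delta\ne0$. Step 3 concludes the proof. □

# C Potential automorphy

## C.1 The statement

Let $F$ be a CM field, split above $p$ over $K=F^+$, with $F\not\subset K(\zeta_p)$. Let $N\ge4$ be even and prime to $p$.

**Theorem C.1.1.** *Let $(x,\kappa)$ be a $P$-ordinary polarized representation of dimension $N$ and multiplier $\varepsilon^{-1}$, with all $\operatorname{gr}_i\otimes\kappa_i^{-1}$ potentially diagonalizable. Assume that its monodromy group contains $\mathrm{SL}_N$, or that it comes from a symplectic representation of $G_K$ whose monodromy group contains $\mathrm{Sp}_N$.*

*Then there are CM fields $L\subset M$, with $F\subset M$, and an algebraic character $\Theta$ of $G_M$, such that $\operatorname{Ind}_M^L(x\otimes\Theta)$ is $p$-adically automorphic. Its filtrations are ordered first by the weights of $\Theta$ and then by the filtrations of $x$. Its twisting characters are the $\kappa_i^{\pm1}$.*

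## C.2 Proof

We construct algebraic characters with given Hodge–Tate weights and given $\psi\psi^c$ by [BLGGT] A.2.5. All auxiliary fields are split at $p$ when first chosen, and linearly disjoint from everything constructed before.

*Step 1: a residual lift.* Let $M_0$ be the composite of $F$ with a totally real quadratic extension of $K$, and put $n_0=4N$. Choose a character $\psi$ of $G_{M_0}$ with $\psi\psi^c=\varepsilon^{2-n_0}$, whose weights at the four places above each $v\mid p$ are far apart. Then $Y=\operatorname{Ind}_{M_0}^K(x\psi)$ is symplectic with multiplier $\varepsilon^{1-n_0}$.

Let $\psi$ ramify, with odd order prime to $p$, at one pair of conjugate places above a totally split place. Then $\bar Y(G_K^0)$ contains an element $\gamma$ with distinct eigenvalues $\alpha,\alpha^{-1},1$, of multiplicities $N,N,2N$.

We apply [BLGGT] 3.1.2, which assumes no irreducibility. Over a totally real extension, disjoint from any given field, $\bar Y^{\rm ss}$ lifts to an ordinary symplectic cuspidal automorphic $r_1$. In the proof given there, $r_1$ comes from a fibre of the Dwork family with $v(t)<0$ at $v\mid p$, and is Steinberg at these places.

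So the monodromy group of $r_1$ is reductive and contains a principal unipotent element. Its derived group is the principal $\mathrm{SL}_2$ or $\mathrm{Sp}_{n_0}$ ([Kz1] 11.6). The multiplicities of $\gamma$ exclude the former. The projector $e_\alpha(\gamma)$ has a non-zero component in each of the three $\mathrm{Sp}_{n_0}$-constituents of $M_{n_0}$. So (H) holds with tests of type I.

Compose with a new imaginary quadratic field and apply B.3.1. We get a CM field $L$ and an ordinary cuspidal automorphic $r_2$ over $L$. It has reduction $\bar Y^{\rm ss}$, monodromy containing $\mathrm{SL}_{n_0}$, very widely spaced weights, and the Jordan types of $Y$ away from $p$.

*Step 2: the tensor product.* After base change, the untwisted graded pieces of $Y$ at each $v\mid p$ connect to sums of crystalline characters, $n_0$ characters in all. Let $L_1/L$ be a cyclic CM extension of degree $n_0$ coming from $L^+$. Put $n=n_0^2$ and $M=M_0L_1$.

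Choose characters $\theta,\theta'$ of $G_{L_1}$ with $\theta\theta^c=\theta'\theta'^c=\varepsilon^{n_0-n}$. At the $n_0$ places above $v$, let $\theta$ have the weights of those $n_0$ characters, and let $\theta'$ have the weights of $r_2$. After a twist of finite order, $\bar\theta=\bar\theta'$. Put
$$X=\operatorname{Ind}_M^L(x\,\psi\,\theta'\omega),\qquad X'=\operatorname{Ind}_{L_1}^L(r_2\,\theta\,\omega').$$
Here $\omega$ and $\omega'$ have large $p$-power order and satisfy $\omega\omega^c=\omega'\omega'^c=1$. Each is totally ramified at its own new pair of conjugate totally split places, and unramified elsewhere.

Both $X$ and $X'$ are polarized, with reduction $(\bar Y\otimes\operatorname{Ind}\bar\theta)^{\rm ss}$. They have the same Jordan types away from $p$. At $p$ they are potentially ordinary for the same parabolic and the same regular weights, and their untwisted graded pieces potentially connect. By cyclic automorphic induction $X'$ is automorphic.

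*Step 3: the condition (H).* Let $\sigma\in\operatorname{Gal}(M/L)$ have order $f$. The elements $g\in G_L^0$ above $\sigma$ for which $x(g^f)$ and $r_2(g^f)$ have distinct eigenvalues form an open set. It is non-empty by the assumptions on monodromy. For $g\notin G_F$, use that $x(g^2)$ is, up to a scalar, $A\cdot{}^tA^{-1}$ with $A$ generic, or the square of a generic symplectic matrix.

The inertia groups of $\omega$ and $\omega'$ rescale the blocks of $X$ and $X'$ independently, by roots of unity of large order. For most rescalings, $g$ becomes a test of type II. Changing one scalar at a time isolates a single block of $X(g)$ or $X'(g)$. As $g$ varies in an open set, strong irreducibility gives all matrices in that block position. As $\sigma$ varies we get all positions. So (H) holds. In particular $X'$ is irreducible, hence cuspidal.

After a last base change, lemmas 0.0.1 and B.1.2 b) give the remaining hypotheses of B.4.1. Hence $X$ becomes $p$-adically automorphic. □
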